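\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\real}{\mathbb{R}}
\newcommand{\init}{\mathrm{init}}
\newcommand{\bry}{\mathfrak{B}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hu}{\hat u}
\newcommand{\bn}{\bar\nabla}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Uniqueness of Ricci Flow Emerging from Neckpinches}
\author{Claude}
\date{Autonomous unpublished manuscript}

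\begin{document}
\maketitle

\begin{abstract}
Carson \cite{Carson} constructed Ricci flows emerging from rotationally symmetric degenerate neckpinches, following the work of Angenent, Caputo, and Knopf \cite{ACK} on nondegenerate ones. We prove that these flows are unique, in every dimension at least three. The competing flow may live on any closed manifold, and nothing is assumed about its symmetry or its curvature. We also show that arbitrary smoothings of the singularity converge to this flow, provided they survive for a common time.
\end{abstract}

\tableofcontents

\section{Introduction}

When Ricci flow on $S^{n+1}$, $n\ge2$, develops a rotationally symmetric neckpinch, each surviving piece is a sphere with a cusp at one point. Perelman \cite{Perelman} expected the flow to continue through such a singularity in a canonical way. Angenent, Caputo, and Knopf \cite{ACK} built a smooth flow out of the cusp of a nondegenerate neckpinch. Carson \cite{Carson} did so for the degenerate neckpinches of \cite{AIK}, and later for a larger class of singular metrics \cite{Carson2}. In each case the cusp is replaced by a Bryant soliton, whose size is given in Table \ref{tab:rates}.

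\begin{table}[h]
\centering
\begin{tabular}{l c c}
\toprule
 & Initial slope $v_{\init}(r)$ & Scalar curvature at the tip, $\lambda(t)^{-2}$\\
\midrule
Nondegenerate & $(n-1)/(4|\log r|)$ & $|\log t|/t$\\
Degenerate & $r^{2b}$, \ $0<b<1$ & $(n-1)^2\,(2(n-1)t)^{-(1+b)}$\\
\bottomrule
\end{tabular}
\caption{Leading order asymptotics for the two kinds of neckpinch. Near the cusp the initial metric is $dr^2/v_{\init}(r)+r^2g_{S^n}$.}
\label{tab:rates}
\end{table}

These flows are subsequential limits of carefully chosen regularizations. The question of their uniqueness was raised in \cite{ACK}, where it is shown that rotationally symmetric evolutions at least share their leading order asymptotics.

The available uniqueness theorems restrict the curvature of the competing flow. Those of Bamler and Kleiner \cite{BK} in dimension three, and of Haslhofer \cite{Haslhofer} and Buttsworth, Hallgren, and Zhang \cite{BHZ} in higher dimensions, concern flows with smooth initial data whose regions of large curvature have canonical neighborhoods. Those of Flower, Lee, and Schulze \cite{FLS} allow singular initial data, but require $|\Rm|\le C/t$ and a lower curvature bound, and both fail here. In general, Ricci flow out of a finite-time singularity need not be unique \cite{AK}. In this paper we show that for neckpinches it is, with no such restrictions.

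\subsection{Main Theorem}

Let $\NP$ be the singular point and $U=S^{n+1}\setminus\{\NP\}$. We call a Ricci flow $(M,g(t))$, $0<t\le T$, \emph{admissible} if $M$ is connected and the flow is complete with bounded curvature on $[t',T]$ for each $t'>0$. Every smooth flow on a closed connected manifold is admissible. The flow \emph{starts from $g_{\init}$ on} an open set $V\subset U$ if $V$ is identified with an open subset of $M$ and $g(t)\to g_{\init}$ in $C^\infty_{\mathrm{loc}}(V)$ as $t\searrow0$. Nothing is required on $M\setminus V$, and $V$ need not be dense.

\begin{theorem}\label{main}
Let $n\ge2$, and let $\bar g(t)$, $0<t\le T$, be one of the flows on $S^{n+1}$ constructed in \cite{Carson} or \cite{ACK}, with singular initial metric $g_{\init}$. More generally, $\bar g$ may be any model flow in the sense of Definition \ref{def:model}.
\begin{enumerate}
\item \textbf{Uniqueness.} Let $(M,g(t))$, $0<t\le T$, be an admissible flow which starts from $g_{\init}$ on $U$. Then the inclusion $U\subset M$ extends to a diffeomorphism $\Theta:S^{n+1}\to M$, and $\Theta^*g(t)=\bar g(t)$ for all $t$.
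\item \textbf{Convergence of regularizations.} Let $U_1\subset U_2\subset\cdots$ be open sets exhausting $U$, and let $(M_i,g_i(t))$, $0<t\le T$, be admissible flows which start from $g_{\init}$ on $U_i$. Then for large $i$ there are diffeomorphisms $\Theta_i:S^{n+1}\to M_i$ such that
\[
\Theta_i^*g_i\to\bar g\quad\text{in }C^\infty_{\mathrm{loc}}(S^{n+1}\times(0,T]),
\]
and $\Theta_i^{-1}$ converges to the identity locally uniformly on $U$.
\end{enumerate}
\end{theorem}

In particular, every admissible flow out of a degenerate neckpinch is a rotationally symmetric flow on the sphere. It has the outer, parabolic, and inner profiles of \cite[Theorem~1.1]{Carson}, and
\[
R(\NP,t)=[1+o(1)]\,\frac{(n-1)^2}{(2(n-1)t)^{1+b}}.
\]

\begin{remark}
In the second part, the cusp may be cut off and replaced by a cap of any geometry and topology. A common lifespan has to be assumed, since such a cap can form singularities of its own. We take the existence of $\bar g$ from \cite{Carson,ACK}. We do not treat noncompact flows whose curvature is unbounded at positive times.
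\end{remark}

\subsection{Outline of Techniques}

We split the unknown flow into an outer region, where the model has radius much larger than $\lambda(t)$, and an inner region, which is the rest of $M$. No curvature bound is available in the inner region until near the end of the proof.

Section \ref{sec:setup} collects background. In Section \ref{sec:outer} we use Kotschwar's energy \cite{Kotschwar} to show that the rescaled outer region is exponentially close to a Bryant soliton. Exponential Bryant asymptotics for ancient cylindrical flows were obtained, by other means, by Bamler and Lai \cite{BL}. In Section \ref{sec:heat} we show that every conjugate heat kernel leaves the inner region in bounded rescaled time.

In Section \ref{sec:rigid} we identify the inner region. We extend the Bryant potential inward by the heat equation. Averaging in time shows that the extension $f$ nearly satisfies the steady soliton equation. A maximum principle then gives $f\ge0$ in the limit. On the other hand, a harmonic map heat flow into the Bryant soliton produces a point where $f\le0$, and equality forces the map to be an isometry.

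The first of these inequalities is a parabolic version of the comparison in Chan and Lai's proof that asymptotically cylindrical steady solitons are Bryant solitons \cite{CL}, and it uses the same comparison tensor. Their theorem does not apply directly, because our blow-up limits are not known in advance to be smooth or to be solitons. The second inequality replaces their use of the positive mass theorem. It rests on the comparison principle of Bamler and Brendle \cite{BB}, which is also the basis of \cite{FLS}. A closely related use of harmonic map heat flow, between steady solitons, appears in work of Fang \cite{Fang}.

In Section \ref{sec:conv} we finish with a barrier argument of the kind used in \cite{AC,BK}; see also the local stability theorem in \cite{Carson2}.

\section{Model Flows, Equations, and Initial Data}\label{sec:setup}

We write $N=n+1$, $a=2(n-1)$, and $\Box=\partial_t-\Delta$. Time derivatives are taken at a fixed point of the manifold.

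\subsection{Model Flows}

Consider a metric $ds^2+\psi^2g_{S^n}$. Where $\psi_s>0$ we use $r=\psi$ as a coordinate and set $v=\psi_s^2$. The radial and spherical sectional curvatures, and the corresponding Ricci eigenvalues, are
\[
K_1=-\frac{v_r}{2r},\qquad K_2=\frac{1-v}{r^2},\qquad \kappa_1=nK_1,\qquad \kappa_2=K_1+(n-1)K_2 .
\]
Under Ricci flow,
\begin{equation}\label{psi}
\partial_t\psi^2=2\psi\psi_{ss}-a(1-v),\qquad
\Box\psi^{-p}=\big(\tfrac12pa-p^2v\big)\psi^{-p-2}.
\end{equation}
Let $\bry(r)$ be the function $v$ for the Bryant soliton whose scalar curvature at the tip is one. Then $\bry(r)\sim(n-1)^2r^{-2}$ as $r\to\infty$.

\begin{definition}\label{def:model}
A \emph{model flow} is a rotationally symmetric Ricci flow $\bar g$ on $S^{n+1}\times(0,T]$ with the following properties. It extends smoothly to $U\times[0,T]$, with $\bar g(0)=g_{\init}$. For small $t\ge0$ it has the form $dr^2/v+r^2g_{S^n}$, $0<r\le r_0$, on a punctured neighborhood of $\NP$. There is a nondecreasing $C^1$ function $\lambda(t)>0$, with $\lambda\to0$ and $\lambda\lambda'\to0$ as $t\searrow0$, such that for small $t$:
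\begin{itemize}
\item[(A1)] $0<v\le1$ and $r|v_r|\le C$;
\item[(A2)] $v(r,t)\to0$ whenever $r\to0$, $t\to0$, and $r/\lambda(t)\to\infty$;
\item[(A3)] $|\Rm|\le C\lambda^{-2}$, and $v(\lambda(t)\sigma,t)\to\bry(\sigma)$ as $t\searrow 0$ for $\sigma$ in some interval $(0,\sigma_*)$.
\end{itemize}
\end{definition}

The initial metrics of \cite{Carson} are those with $|\psi_s|<1$ between the poles, $\psi^2|K_1-K_2|$ bounded, $\psi$ increasing near $\NP$, and $v_{\init}=(1+o(1))r^{2b}$. The resulting flows are model flows, with $\lambda$ as in Table \ref{tab:rates}. Indeed, the bounds on $\psi_s$ and $\psi^2|K_1-K_2|$ are preserved \cite[Section~2.2]{Carson}, which gives (A1). The outer and parabolic profiles in \cite[Theorem~1.1]{Carson} give $v\le C(r^{2b}+\lambda^2/r^2)$, hence (A2). The curvature estimate and inner profile in that theorem are (A3). The flows of \cite[Theorem~1]{ACK} are model flows for the same reasons; their curvature estimate is \cite[Lemma~10]{ACK}.

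Fix a model flow, and note that $\lambda^2=o(t)$. Let $\rho$ be a smooth truncation of $\psi$, equal to $\psi$ where $r\le r_0/2$ and to a positive constant outside $\{r<r_0\}$. Put
\[
\ell=\min(\rho,\sqrt t).
\]
By (A1) and Shi's estimates, for small $t$,
\begin{equation}\label{modelbds}
|\bn\rho|\le1,\qquad \rho|\partial_t\rho|+\rho|\bn^2\rho|\le C,\qquad |\bn^k\overline{\Rm}|\le C_k\rho^{-2}\ell^{-k}.
\end{equation}
The $\bar g(t)$-ball $B(x,t,\rho/2)$ has volume at least $c\rho^N$.

\begin{lemma}\label{neck}
Let $\delta>0$ be small. If $D$ is large, and then $t_1$ is small, the following hold for $t\le t_1$.
\begin{enumerate}
\item Where $D\lambda\le\rho\le\sqrt t/\delta$, we have $v\le\delta$ and $|\partial_t\rho^2+a|\le\delta$.
\item If $\rho(x,t)\ge D\lambda(t)$ and $t'\le t$, then $\rho(x,t')\ge D\lambda(t')$ and $\rho(x,t')\ge(1-\delta)\rho(x,t)$. Moreover, integrating in time at the point $x$,
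\begin{equation}\label{worldline}
\int_{t'}^t\frac{1}{\rho\ell}\le C+C\log\frac{\rho(x,t')}{\rho(x,t)},\qquad
\int_0^t\frac{\rho(x,t)}{\rho}\,\frac{1}{\rho^{1/2}\ell^{3/2}}\le C,
\end{equation}
where $C$ depends only on the model.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first region, $|\psi_{sss}|\le C_\delta\psi^{-2}$ by \eqref{modelbds}, and $\psi_s$ is as small as we like by (A2). Interpolation shows that $\psi\psi_{ss}$ is small, and \eqref{psi} gives the first part.

Now follow $x$ backward in time. The function $\rho^2$ grows at a rate between $1$ and $C$ until $\rho\ge\sqrt t/\delta$. From then on it changes by a factor $1+O(\delta^2)$. Since $D\lambda\le\sqrt t$, this gives the lower bounds for $\rho(x,t')$. For \eqref{worldline}, use $\rho$ as the variable of integration while $\ell=\rho$. While $\ell=\sqrt t$, the function $\rho$ is constant up to a bounded factor.
\end{proof}

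\subsection{The Bryant Soliton}

Let $g_B(t)$, $t\in\real$, be the Bryant flow on $\real^N$, with tip $o$, radius function $\psi_B$, and scalar curvature $R_B$, normalized by $R_B(o)=1$. Its potential $u\ge0$, with $u(o)=0$, satisfies
\begin{equation}\label{soliton}
\nabla^2u=\Rc,\qquad R_B+|\nabla u|^2=1,\qquad \partial_tu=-|\nabla u|^2,\qquad \Box u=-1 .
\end{equation}
We use the following standard facts \cite{Bryant}. At infinity, $u$, $\psi_B^2$, $R_B^{-1}$, and the distance to $o$ are comparable. All sectional curvatures are at least $cR_B^2$, and $|\nabla^k\Rm|\le C_kR_B^{1+k/2}$. The quantities $\kappa_1$, $\kappa_2$, and $u$ are smooth functions of $R_B\in(0,1]$, with $\kappa_1=\kappa_2$ at $R_B=1$. Writing $u=\Upsilon(R_B)$, we have
\begin{equation}\label{upsilon}
\Upsilon\ge0,\qquad \Upsilon'=-\frac1{2\kappa_1}=O(R_B^{-2}).
\end{equation}

If $t_j\searrow0$ and $\lambda_j/\lambda(t_j)\to1$, then
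\begin{equation}\label{blowup}
\lambda_j^{-2}\,\bar g(t_j+\lambda_j^2t)\to g_B(t)
\end{equation}
smoothly on compact subsets of $\real^N\times\real$, in normal coordinates at $(\NP,t_j)$. Indeed, $\lambda\lambda'\to0$ and (A3) give a complete rotationally symmetric limit, each slice of which is the Bryant metric near the pole. By analyticity \cite{Bando} each slice is the Bryant metric everywhere, and then \eqref{psi} determines the flow.

The curvature of any metric acts on symmetric tensors by $\mathring R(H)\xi=\sum H_{ik}R(\xi,e_i)e_k$, with the sign for which $\mathring R(I)=\Rc$. Let $\Lambda$ be the largest eigenvalue of this action.

\begin{lemma}\label{brysuper}
On the Bryant flow, $\Box R_B\ge2\Lambda R_B$. For each $p>2$ there is a smooth positive function $\phi_p=\phi_p(\psi_B)$, equal to $\psi_B^{-p}$ for large $\psi_B$, such that
\[
\Box\phi_p\ge(2\Lambda+c_pR_B)\phi_p,\qquad c_p>0.
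\]
\end{lemma}

\begin{proof}
Put $\chi=|\Rc|^2/R_B$, so that $\Box R_B=2\chi R_B$. We first check the Anderson--Chow inequality $\Lambda\le\chi$ (compare \cite{AC,BHZ}). The operator $\mathring R$ is negative on mixed tensors and on trace-free spherical tensors. On the remaining two-dimensional space, $\chi-\mathring R$ has the matrix
\[
\begin{pmatrix}\chi&-\sqrt nK_1\\-\sqrt nK_1&\chi-(n-1)K_2\end{pmatrix},
\qquad\text{with determinant}\quad
\frac{\kappa_1^2}n\Big(\frac{N|\Rc|^2}{R_B^2}-1\Big)\ge0 .
\]

For a function $\theta$ of $\psi_B$, and with $s$ the distance to $o$, \eqref{soliton} gives
\[
(\Box-2\chi)(R_B\theta)=\frac{J_s}{\psi_B^nR_Be^u},\qquad J=-\psi_B^nR_B^2e^u\theta_s .
\]
Take $\theta=\psi_B^{-p}/R_B$ for large $s$. Since $2\chi=(a+o(1))\psi_B^{-2}$ and $p>2$, \eqref{psi} gives the desired inequality there. In particular $J_s$ grows exponentially, so $J>0$ for large $s$. Extend $J$ inward in the form $J=\int_0^s\psi_B^n\zeta\,ds$, with $\zeta$ smooth, radial, and positive. The resulting $\theta$ is smooth and decreasing, hence positive, and $\phi_p=R_B\theta$ works.
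\end{proof}

\subsection{Harmonic Map Heat Flow}

Let $F$ solve $\partial_tF=\Delta F$ between two $N$-dimensional Ricci flows. We measure its distortion by
\[
H=dF\circ dF^*-I,
\]
a symmetric endomorphism of the pulled-back tangent bundle of the target. Write $H=H_+-H_-$ for its positive and negative parts. In evolving orthonormal frames, Bochner's formula reads $\Box\,dF=\mathring R(H)\circ dF$, where $\mathring R$ belongs to the target. The curvature of the domain cancels, as in \cite{BB}. Therefore
\begin{equation}\label{boxH}
\Box H=-2\sum_{i,k}\nabla_kdF(e_i)\otimes\nabla_kdF(e_i)+\mathring R(H)(I+H)+(I+H)\mathring R(H).
\end{equation}
For a time-dependent function $\phi$ on the target,
\begin{equation}\label{chain}
\Box(\phi\circ F)=(\Box\phi)\circ F-\ip{\nabla^2\phi}{H}.
\end{equation}
If the domain is closed and the target is complete with bounded geometry, the solution exists as long as $H$ stays bounded. Where both flows have bounded geometry, a bound on $H$ gives local bounds on all derivatives of $F$. These extend to the initial time where the initial map has bounded derivatives.

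\subsection{Cited Estimates}\label{sec:cited}

We use pseudolocality in the following form \cite{Perelman,Lu}. For each $c>0$ there is $\epsilon>0$ such that, in a complete flow of bounded curvature, if $B(x,t,r)$ has $|\Rm|\le r^{-2}$ and volume at least $cr^N$, then $|\Rm|\le(\epsilon r)^{-2}$ on $B(x,t',\epsilon r)$ for $t\le t'\le t+(\epsilon r)^2$.

Let $d\nu_{x,t;s}=\cK(x,t;\cdot,s)\,dV_s$ be the conjugate heat kernel measure of such a flow. For bounded functions with bounded $\Box\varphi$,
\begin{equation}\label{duhamel}
\varphi(x,t)=\int\varphi\,d\nu_{x,t;s}+\int_s^t\!\!\int\Box\varphi\,d\nu_{x,t;s'}\,ds' .
\end{equation}
If $\Box\varphi=0$, then $\Box|\nabla\varphi|^2=-2|\nabla^2\varphi|^2$ and $\Box\varphi^2=-2|\nabla\varphi|^2$. So a $1$-Lipschitz function has variance at most $2(t-s)$ under $\nu_{x,t;s}$. From $\Box R\ge2R^2/N$ we get, on an admissible flow,
\begin{equation}\label{scalar}
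R\ge-\frac N{2t},\qquad \int R\,d\nu_{x,t;s}\le\frac N{2(t-s)} .
\end{equation}
The second bound holds because $y(s)=\int R\,d\nu_{x,t;s}$ satisfies $y'\ge2y^2/N$ and stays finite up to $s=t$.

Now suppose that the manifold is closed, $R\ge-1$, and $0<t-s\le\tau_0$. Let
\[
\cN_s(x,t)=-\int\log \cK\,d\nu_{x,t;s}-\tfrac N2\log(4\pi e(t-s))
\]
be the pointed Nash entropy. We use three results.
\begin{itemize}
\item[(C1)] \cite{Zhang} If $\Box V=0$ and $0<V\le1$ on $(s,t]$, then $|\nabla\sqrt{\log(e/V)}|\le(t-s)^{-1/2}$ at time $t$.
\item[(C2)] \cite[Proposition~5.2, Theorems 5.9, 7.1, 8.1]{Bam1} The entropy $\cN_s$ is nondecreasing in $s$, and with $C=C(N,\tau_0)$,
\begin{gather*}
|\nabla\cN_s|^2\le\frac N{2(t-s)}+1,\qquad \Box\cN_s\ge-\frac N{2(t-s)},\\
\cK(x,t;\cdot,s)\le\frac{Ce^{-\cN_s(x,t)}}{(t-s)^{N/2}},\qquad
\frac{|B(x,t,\sqrt{t-s})|}{(t-s)^{N/2}}\le Ce^{\cN_s(x,t)} .
\end{gather*}
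\item[(C3)] \cite[Proposition~16.1]{Bam2} For each $Y$ there is $\epsilon>0$ with the following property. Suppose that $\cN_{t-r^2}(x,t)\ge-Y$. Suppose that $y_1,\dots,y_N$ solve the heat equation on $[t-r^2/\epsilon,t]$, vanish at $(x,t)$, and satisfy
\[
\int_{t-r^2/\epsilon}^{t}\int|\ip{\nabla y_i}{\nabla y_k}-\delta_{ik}|\,d\nu_{x,t;s}\,ds\le\epsilon r^2\quad\text{for all }i,k.
\]
Then $|\Rm|(x,t)\le(\epsilon r)^{-2}$. (In fact $N-1$ functions suffice.)
\end{itemize}

\section{Estimates in the Outer Region}\label{sec:outer}

From now on $(M_i,g_i)$ is a sequence as in the second part of Theorem \ref{main}. It is enough to prove that part for a subsequence of any given subsequence, so we pass to subsequences freely. In this section, norms, balls, and volumes are those of the model.

\subsection{An Energy Inequality}

For a Ricci flow $g$ defined on part of $U\times[0,T]$, set
\[
h=g-\bar g,\qquad \Gamma=\nabla-\bn,\qquad S_k=\nabla^k\Rm-\bn^k\overline{\Rm},\qquad S=S_0,
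\]
where curvature is viewed as a $(3,1)$ tensor. Following \cite{Kotschwar}, define the energy density
\[
\mathsf e=(\rho/\ell)|h|^2+\rho^2|\Gamma|^2+\rho^4|S|^2 .
\]
We work in regions where
\begin{equation}\label{control}
|h|\le\tfrac12,\qquad \mathsf e\le C,\qquad |\nabla^k\Rm|\le C_k\rho^{-2}\ell^{-k}\quad(k\ge0).
\end{equation}

\begin{lemma}\label{energy}
If \eqref{control} holds on the support of a Lipschitz function $\omega$, compactly supported in space, then
\[
\frac d{dt}\int\mathsf e\,\omega^2\le\int\mathsf e\Big(\partial_t(\omega^2)+\frac94|\bn\omega|^2+\frac{C\omega^2}{\rho\ell}\Big).
\]
\end{lemma}

\begin{proof}
Subtracting the evolution equations of the two flows gives
\begin{equation}\label{odes}
\partial_th=-2\tr S,\qquad |\partial_t\Gamma|\le C|S_1|+\frac{C|h|}{\rho^2\ell},\qquad \bn S_k=S_{k+1}+\Gamma*\nabla^k\Rm .
\end{equation}
As in \cite{Kotschwar}, it also gives $\partial_tS=\bar\Delta S+\dv V+W$, where
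\[
|V|\le C\rho^{-2}(\ell^{-1}|h|+|\Gamma|),\qquad |W|\le C\rho^{-2}(\rho^{-2}|h|+\ell^{-1}|\Gamma|+|S|).
\]
Thus $\rho^4|V|^2+\rho^4|S||W|\le C\mathsf e/(\rho\ell)$. For any $\delta>0$, the time derivative of the first two terms of $\mathsf e$ is at most $\delta\rho^4|\bn S|^2+C_\delta\mathsf e/(\rho\ell)$. In the third term, integrating $\bar\Delta S$ by parts produces
\[
\rho^4\big(-2\omega^2|\bn S|^2+4|\omega||\bn\omega||S||\bn S|\big)\le\rho^4\big(-\tfrac2{21}\omega^2|\bn S|^2+\tfrac{21}{10}|\bn\omega|^2|S|^2\big).
\]
The remaining terms come from $V$, $W$, and derivatives of $\rho$ and $\bar g$. They are absorbed using Young's inequality and \eqref{modelbds}.
\end{proof}

\subsection{Polynomial Decay}

For a small constant $\gamma$, chosen below, let
\[
m(x,t)=\rho^{-N}\int_{B(x,t,\gamma\rho)}\mathsf e .
\]
If \eqref{control} holds on this ball, then there are $\alpha_k>0$ such that, at its center,
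\begin{equation}\label{interp}
\rho^2\ell^k|S_k|\le C_k\big((\rho/\ell)^Nm\big)^{\alpha}\qquad\text{for }0<\alpha\le\alpha_k .
\end{equation}
To see this, freeze $\rho$ and $\ell$ at the center and put $\tilde S_k=\rho^2\ell^kS_k$. By \eqref{odes}, these tensors are bounded and Lipschitz at scale $\ell$, and $\tilde S_{k+1}=\ell\bn\tilde S_k+O(\ell|\Gamma|)$. On $B(x,t,\gamma\ell)$, the mean squares of $\tilde S_0$ and $\ell\Gamma$ are at most $C(\rho/\ell)^Nm$. This gives the case $k=0$ on a smaller ball. To pass from $k$ to $k+1$, average $\tilde S_{k+1}$ against a bump function, integrate by parts, and optimize the radius of the bump.

\begin{lemma}\label{bootstrap}
There is $\gamma>0$ such that for every large $q$ there are $D$ and $t_1$ with the following property. Let $\epsilon>0$ and $\mu=D\lambda+\epsilon$. For all large $i$, the flow $g=g_i$ satisfies \eqref{control}, \eqref{interp}, and $m\le(\mu/\rho)^q$ on $\{\rho\ge\frac32\mu,\ t\le t_1\}$.
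\end{lemma}

\begin{proof}
After $q$ we choose, in order, $\eta$ small, $L$ large, $D$ large, and $t_1$ small. Constants $C$ are independent of all of these, and of $\epsilon$ and $i$. The choice of $D$ and $t_1$ lets us use Lemma \ref{neck} on $\{\rho\ge\mu/4\}$ with $\delta$ as small as needed. Take $i$ so large that $U_i\times[0,t_1]$ contains the compact set $\{\rho\ge\epsilon/10\}$. On the compact set
\[
\cE=\{(x,t):t\le t_1,\ \rho(x,t')\ge\mu(t')\text{ for all }t'\le t\}
\]
we claim that
\begin{equation}\label{claim}
|h|+\rho|\Gamma|+\ell^2|S|<\tfrac14,\qquad m<\eta(\mu/\rho)^q .
\end{equation}
Both left sides vanish at $t=0$. Suppose that the claim first fails at $(x_0,t_0)\in\cE$. Then the weak inequalities hold on $\cE$ up to time $t_0$.

\textbf{Extending control slightly beyond $\cE$.} We show that \eqref{control} holds on
\[
\{\rho\ge(1-10\gamma)\mu,\ t\le t_0\}.
\]
Take a point $(z,t)$ of this set and let $r=\rho(z,t)$. Suppose first that $t\le\delta_0r^2$, with $\delta_0$ a small constant. Pseudolocality from times tending to $0$ and Shi's estimates give the curvature bounds. Integrating them gives $|h|\le Ct/r^2$ and $r|\Gamma|\le C\sqrt t/r$.

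Now suppose that $t\ge\delta_0r^2$. Let $\delta_1\ll\delta_0$, $t'=t-\delta_1r^2$, and $\gamma=\delta_1/100$. By Lemma \ref{neck}, $\rho^2\ge(1+\delta_1)r^2$ on $B(z,t,r)\times[t'-\delta_1r^2,t']$, and this set lies in $\cE$. There $|h|\le\frac14$ and $|\Rm|\le C(\delta_0)r^{-2}$. Pseudolocality at time $t'$ extends the curvature bound near $z$ up to time $t$, with a constant independent of $\delta_1$. So $|h|\le\frac12$ if $\delta_1$ is small. Shi's estimates and integration from time $t'$ give the rest of \eqref{control}.

\textbf{Improving the first inequality.} Use \eqref{interp} for $k=0,1$, with a fixed $\alpha\le1/(2N)$. It gives $\ell^2|S|\le C\eta^\alpha$ on $\cE$. By \eqref{odes}, the function $y=|h|+\rho|\Gamma|$ satisfies, at the point $x_0$,
\[
\partial_ty\le\frac C{\rho\ell}\Big(y+(\rho/\ell)^{1/2}m^\alpha\Big),\qquad m\le\eta\min\Big(1,\frac{\rho(x_0,t_0)}\rho\Big)^q .
\]
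If $q$ is large, Gronwall's inequality and \eqref{worldline} give $y(x_0,t_0)\le C\eta^\alpha$. So the first inequality in \eqref{claim} is strict when $\eta$ is small.

\textbf{Improving the second inequality.} Now let $r=\rho(x_0,t_0)$ and $m_0=\eta(\mu(t_0)/r)^q$. We have $m\le C$ where $\rho\ge(1-5\gamma)\mu$, and $\{\rho\ge2\mu\}\subset\cE$. Hence
\[
m\le m_1:=C4^q\eta^{-1}m_0\qquad\text{on }\{\rho\ge(1-5\gamma)r,\ t\le t_0\}.
\]

Suppose that $t_0\le r^2/L$. Apply Lemma \ref{energy} on $[0,t_0]$, with a fixed cutoff supported in $B(x_0,t_0,2\gamma r)$. This gives $m(x_0,t_0)\le Cm_1/L$, which is less than $m_0$ for large $L$.

Suppose instead that $t_0\ge r^2/L$, and put $s_0=\max(t_0-r^2,0)$. By Lemma \ref{neck}, the ball $B(x_0,t_0,Lr)$ lies in an almost round cylinder of radius $r$. On this ball $(1-5\gamma)r\le\rho\le Cr$ during $[s_0,t_0]$. At time $s_0$ we have $m\le2^{-q/2}m_0$ on the ball, because either $s_0=0$ or $\rho^2\ge2r^2$ there. Apply Lemma \ref{energy} with $\omega=(e^{-d/r}-e^{-L})_+$, where $d$ is the $\bar g(t_0)$-distance from $x_0$. This weight satisfies $|\bn\omega|^2\le Cr^{-2}(\omega^2+e^{-2L})$. The cylinder has linear volume growth, so
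\[
m(x_0,t_0)\le C2^{-q/2}m_0+CLe^{-2L}m_1 .
\]
This is less than $m_0$ if $q$ is large and then $L$ is large.

This contradiction proves \eqref{claim}, and the first step now applies up to time $t_1$. Since $\{\rho\ge\frac32\mu\}\subset\cE$, the lemma follows.
\end{proof}

\begin{theorem}\label{outer}
There are $D$ and $t_1$ such that a subsequence of the $g_i$ converges locally smoothly on $\{\rho\ge D\lambda\}\subset U\times[0,t_1]$, and the limit $g$ satisfies
\begin{equation}\label{poly}
\rho^k|\bn^k(g-\bar g)|\le C_{k,q}(\lambda/\rho)^q\qquad\text{for all }k,q .
\end{equation}
\end{theorem}

\begin{proof}
Apply Lemma \ref{bootstrap} with one value of $q$, double $D$, and let $\epsilon\to0$. Shi's estimates in the form that uses bounds on the initial data \cite[Chapter~14]{book} give the convergent subsequence.

The limit satisfies $m\le C_q(\lambda/\rho)^q$ for every $q$. Indeed, at points not covered by Lemma \ref{bootstrap} for that $q$, the ratio $\lambda/\rho$ is bounded below and $m\le C$. Since $\ell\ge\lambda$, \eqref{interp} shows that $\rho^{k+2}|S_k|$ is smaller than every power of $\lambda/\rho$.

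Assume \eqref{poly} for derivatives of order less than $k$. By \eqref{odes}, $\bn^kS-S_k$ is $O(\rho^{-2}|\bn^kh|)$ plus terms containing lower derivatives of $h$. The commutator $[\partial_t,\bn^k]h$ contains only lower derivatives. Using $\ell\ge\lambda$ again,
\[
\partial_t|\bn^kh|\le C_k\rho^{-2}|\bn^kh|+C_{k,q}\rho^{-k-2}(\lambda/\rho)^q .
\]
Integrate from $t=0$ using \eqref{worldline}, with $q$ large.
\end{proof}

\subsection{Exponential Decay}\label{sec:exp}

Choose $t_j\searrow0$ and set $\lambda_j=\lambda(t_j)$. Pass to a subsequence $(M_j,g_j)$ so that $g_j$ itself satisfies \eqref{control} and \eqref{poly} on $\{\rho\ge D\lambda,\ t_j/2\le t\le t_1\}$, the latter for $k,q\le j$ and with doubled constants. \emph{Until the end of Section \ref{sec:rigid} we rescale $g_j$ as in \eqref{blowup}}, keeping its name.

Through \eqref{blowup} and the inclusions $U_j\subset M_j$, compact parts of $\{\psi_B\ge2D\}\subset\real^N\times\real$ lie in $M_j\times\real$ for large $j$. There a subsequence of the $g_j$ converges smoothly to a Ricci flow $g_\infty$. By \eqref{poly}, $g_\infty-g_B$ and its derivatives decay faster than any power of $u$, uniformly in time.

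\begin{lemma}\label{exp}
For all $k$ and all times, $|\nabla^k(g_\infty-g_B)|\le C_ke^{-3u/4}$.
\end{lemma}

\begin{proof}
Lemma \ref{energy} holds for $g_\infty$ and $g_B$, with $\rho=\ell=\psi_B$. By the rapid decay, it holds for weights of polynomial growth. Fix $t_0$, and for $t\le t_0$ take
\[
\omega=\chi(u)\,\frac{u^q\exp\big(\frac45\min(u,L)\big)}{u+t_0-t}.
\]
Here $\chi$ is a cutoff equal to $0$ for $u\le u_*$ and to $1$ for $u\ge u_*+1$, and $L>u_*+1$. Where $\chi=1$, the derivative $\beta=\partial_u\log\omega$ lies between $(q-1)/u$ and $5/6$, provided $u_*\ge30q$. By \eqref{soliton}, the bracket in Lemma \ref{energy} is then at most
\[
\Big(\big(-2\beta+\tfrac94\beta^2\big)|\nabla u|^2+\frac Cu\Big)\omega^2\le\Big(-\frac\beta{16}+\frac Cu\Big)\omega^2\le0,
\]
if $q$ and then $u_*$ are large. The region $u_*\le u\le u_*+1$ contributes at most $C(1+t_0-t)^{-2}$, with $C$ independent of $L$. For fixed $L$, the energy tends to $0$ as $t\to-\infty$.

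Integrating in time and letting $L\to\infty$ bounds $\int|g_\infty-g_B|^2e^{8u/5}$ at time $t_0$, independently of $t_0$. Since $3/4<4/5$, interpolation on unit balls with the uniform derivative bounds gives the result.
\end{proof}

\section{Heat Flow in the Inner Region}\label{sec:heat}

Fix a large $u_0$, and let $L_j\to\infty$ so slowly that $g_j$ satisfies the estimate of Lemma \ref{exp} for $k\le L_j$, with doubled constants, on $\{u_0\le u\le4L_j\}$ during time intervals which exhaust $\real$. Let $\hu$ be a smooth truncation of $u$, with slope in $[0,1]$ and bounded second derivative, which equals $u$ for $u_0+1\le u\le L_j$ and is constant for $u\le u_0$ and for $u\ge L_j+1$.

Each sphere $\{u=L\}$ bounds a ball in $M_j$ around the South Pole. So $\hu$ extends by constants to all of $M_j$. For $u_0+1\le L<L_j$ the \emph{cap} $\{\hu\le L\}$ is connected, and it contains the whole unknown part of $M_j$. Put
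\[
w=e^{-3\hu/4}.
\]
From here on, derivatives on $M_j$ refer to $g_j$. If $u_0$ is large, then \eqref{soliton} gives
\begin{equation}\label{hu}
\begin{gathered}
|\nabla\hu|\le1\ \text{ and }\ |\Box\hu|\le C\ \text{ on }M_j,\qquad |\Box\hu+1|\le Cw\ \text{ on }\{\hu\le L_j\},\\
\Box w\ge w/8\ \text{ on }\{u_0+1\le\hu\le L_j\}.
\end{gathered}
\end{equation}

By a \emph{bounded set} we mean a set $\{\hu\le L,\ |t|\le L\}$ with $L$ independent of $j$. This does not imply any bound on diameter. A sequence of points is \emph{bounded} if it stays in a bounded set. Unless stated otherwise, $o(1)$ tends to zero as $j\to\infty$, uniformly on bounded sets, and constants are independent of $j$ and of time. Estimates on a bounded set are asserted for all large $j$.

By \eqref{scalar} and $\lambda^2=o(t)$, we have $R\ge-o(1)$ on all of $M_j$. By \eqref{hu}, \eqref{duhamel}, and the variance bound,
\begin{equation}\label{tight}
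\int\big(\hu-\hu(x,t)\big)^2d\nu_{x,t;t-\tau}\le C(\tau+\tau^2).
\end{equation}

\subsection{Leaving the Cap}

\begin{lemma}\label{exit}
For large $j$ the manifold $M_j$ is closed. Moreover,
\[
\int w\,d\nu_{x,t;s}\le Ce^{-c(t-s)}w(x,t)+o(1),
\]
uniformly for $x\in M_j$ and for $s\le t$ in any bounded interval.
\end{lemma}

\begin{proof}
Fix a large $\tau$, and let $y(x)=\int\hu\,d\nu_{x,s+\tau;s}$. The variance of $\hu$ under this measure is at most $2\tau$. Suppose that $y(x)=2\tau^{3/4}$ at some point. Then at least half of the measure lies in $\{\tau^{3/4}\le\hu\le3\tau^{3/4}\}$, where $R\ge c\tau^{-3/4}$. This contradicts the upper bound $N/(2\tau)$ in \eqref{scalar}.

At the South Pole $y\ge L_j-C\tau$. As $M_j$ is connected, $y>2\tau^{3/4}$ everywhere. If $M_j$ were noncompact, $y$ would tend to $\min\hu$ at infinity, because $\hu-\min\hu$ has compact support and the curvature is bounded. So $M_j$ is closed.

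Let $W(x,t)=\int w\,d\nu_{x,t;s}$, which solves the heat equation. By the lower bound on $y$ and Chebyshev's inequality, $W\le C\tau^{-1/2}$ on $M_j$ for $t\ge s+\tau$. By \eqref{tight}, $W=o(1)$ uniformly on $\{\hu\ge L_j\}$. We apply the maximum principle twice on $\{u_0+1\le\hu\le L_j\}$, using $\Box w\ge w/8$. First, since $W\le1$, we get $W\le Cw+o(1)$ for $t\ge s$. Then we get
\[
W\le C\big(\tau^{-1/2}+e^{-(t-s-\tau)/8}\big)w+o(1)\qquad\text{for }t\ge s+\tau .
\]
Both bounds hold on all of $M_j$, with $C$ independent of $\tau$. For large $\tau$ we obtain $W\le w/2+o(1)$ at time $s+2\tau$. Iterating proves the lemma.
\end{proof}

Together with \eqref{tight}, this shows that for each large $L$ there are $\tau\ge1$ and $L'$ with
\begin{equation}\label{half}
\nu_{x,t;t-\tau}(\{L<\hu\le L'\})\ge\tfrac12\qquad\text{whenever }\hu(x,t)\le L .
\end{equation}

\begin{lemma}\label{volume}
The cap $\{\hu\le L\}$ has volume at most $C(L)$, and $\cN_{t-1}(x,t)\ge-C(L)$ on it.
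\end{lemma}

\begin{proof}
Let $s=t-\tau$. Evolve the characteristic function of $\{L<\hu\le L'\}$ by the heat equation from time $s$. Since $R\ge-1$, its integral grows by at most a factor $e^\tau$. By \eqref{half} the solution is at least $\frac12$ on the cap at time $t$. This bounds the volume.

Unit balls centered in $\{L<\hu\le L'\}$ have volume at least $c$. So (C2) gives $\cN_{s-1}(\cdot,s)\ge-C$ on this set. This function is Lipschitz, so its variance under $\nu_{x,t;s}$ is bounded. By \eqref{half} its mean is bounded below. Now \eqref{duhamel} and (C2) give $\cN_{t-1}(x,t)\ge\cN_{s-1}(x,t)\ge-C(L)$.
\end{proof}

\subsection{Changing the Base Point}

The next lemma takes the place of a Harnack inequality.

\begin{lemma}\label{harnack}
Let $E_j\ge0$ be uniformly bounded functions on $M_j\times[s_0,t_0]$. Suppose that
\[
\int_{s_0}^{t}\!\int E_j\,d\nu_{x,t;s}\,ds\to0
\]
for $(x,t)$ running through one bounded sequence $(x_j,t_0)$. Then the same holds uniformly on bounded sets with $s_0\le t\le t_0$.
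\end{lemma}

\begin{proof}
We may assume $E_j\le1$. After passing to a subsequence, $\int E_j\,d\nu_{x_j,t_0;s}\to0$ for almost every $s<t_0$. Fix such an $s$, and let $V(x,t)=\int E_j\,d\nu_{x,t;s}$. We may assume $V>0$. By dominated convergence, it suffices to show that $V\to0$ on bounded sets with $t\ge s+2\delta$, for every small $\delta>0$. By \eqref{tight}, it suffices to do so at time $s+2\delta$. Again by \eqref{tight}, we already know that $V(z_j,s+2\delta)\to0$ for some bounded sequence $z_j$.

By (C1), $\zeta=\sqrt{\log(e/V(\cdot,s+\delta))}$ is uniformly Lipschitz. Write $\nu_x=\nu_{x,s+2\delta;s+\delta}$ and $\bar\zeta(x)=\int\zeta\,d\nu_x$. The variance of $\zeta$ under $\nu_x$ is bounded. So along any sequence of points, $V(x,s+2\delta)\to0$ if and only if $\bar\zeta(x)\to\infty$. It remains to bound the oscillation of $\bar\zeta$ on a cap $\{\hu\le L\}$.

For $x$ in this cap, $\nu_x$ gives mass at least $\frac12$ to
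\[
\{|\zeta-\bar\zeta(x)|\le C\}\cap\{\hu\le L+C\}.
\]
The density of $\nu_x$ is bounded, by (C2) and Lemma \ref{volume}. So this set has volume at least $c$. Two such sets are disjoint if the values of $\bar\zeta$ differ by more than $2C$, and all of them lie in a cap of bounded volume. Since the cap is connected, the values of $\bar\zeta$ fill an interval. The length of this interval is therefore bounded.
\end{proof}

\section{Rigidity in the Inner Region}\label{sec:rigid}

\subsection{An Approximate Soliton Potential}

For a solution of $\Box f=-1$, put
\[
A=1-|\nabla f|^2,\qquad Z=A-2\Delta f+R .
\]
Using $\Box\Delta f=2\ip{\Rc}{\nabla^2f}$ and $\Box R=2|\Rc|^2$, we find
\begin{equation}\label{boxZ}
\Box A=2|\nabla^2f|^2,\qquad \Box Z=2|\Rc-\nabla^2f|^2 .
\end{equation}
The second identity is a forward analogue of Perelman's formula for the $\mathcal F$-functional \cite{Perelman}. For $f=u$ on the Bryant flow, $A=R_B$ and $Z=0$.

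\begin{lemma}\label{potential}
There are solutions of $\Box f_j=-1$ on $M_j$, defined on time intervals which exhaust $\real$, such that $A\ge0$ and $Z\ge-C$ everywhere, and
\[
|f_j-\hu|\le Cw+o(1),\qquad Z\ge-o(1).
\]
\end{lemma}

\begin{proof}
Fix $T'$, and solve the equation with $f=\hu$ at time $-T'$. At that time $A\ge0$ and $Z\ge-C$ everywhere, and $Z\ge-Cw$ on $\{\hu\le L_j\}$. The first two bounds persist by \eqref{boxZ}. By Lemma \ref{exit} and \eqref{tight}, $Z\ge-Ce^{-c(t+T')}-o(1)$.

Applying \eqref{duhamel} to $f-\hu$, and using \eqref{hu}, \eqref{tight}, and Lemma \ref{exit}, gives $|f-\hu|\le Cw+o(1)$ with $C$ independent of $T'$. Now let $T'\to\infty$ slowly with $j$.
\end{proof}

By interior estimates, a subsequence of the $f_j$ converges smoothly on $\{u>u_0+1\}$. The limit satisfies $f_\infty-u=O(w)$. In the next proof, $O(\cdot)$ includes all derivatives and is uniform in time.

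\begin{lemma}\label{average}
After translating $g_j$ and $f_j$ in time and passing to a subsequence, we may assume that $Z(g_\infty,f_\infty)=0$ on $\{u>L\}$, for some $L$ and all times.
\end{lemma}

\begin{proof}
Write $Z$ for $Z(g_\infty,f_\infty)\ge0$. Pull back by the soliton diffeomorphisms, so that $g_B$ and $u$ become independent of time. With $X=\nabla^{g_B}u$, the equations become
\[
\partial_tg_\infty=-2\Rc+\mathcal L_Xg_\infty,\qquad \partial_tf_\infty=\Delta f_\infty+Xf_\infty-1 .
\]
Average $g_\infty$, $f_\infty$, and $Z$ over $O(n+1)$ and over $t\in[0,T']$. Along a sequence $T'\to\infty$ the averages converge smoothly, to limits $\check g$, $\check f$, and $\check Z$.

\textbf{The average of $Z$ decays quadratically.} Expand any differential expression in $(g_\infty,f_\infty)$ about $(g_B,u)$. The linear part commutes with averaging, and the remainder is $O(w^2)$. Time derivatives average to zero. So for large $u$, computing with $\check g$,
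\[
2\Rc=\mathcal L_X\check g+O(w^2),\qquad \Delta\check f+X\check f=1+O(w^2),\qquad \check Z=Z(\check g,\check f)+O(w^2).
\]
Since $\check g$ is rotationally symmetric, $X$ is the $\check g$-gradient of a radial function $y=u+O(w)$. Hence $\Rc=\nabla^2y+O(w^2)$. The contracted Bianchi identity gives $\nabla(R+|\nabla y|^2)=O(w^2)$. Integrating from infinity, $R+|\nabla y|^2=1+O(w^2)$. Substituting for $R$ and $\Delta\check f$,
\[
\check Z=1-|\nabla\check f|^2-2\big(1-\ip{\nabla y}{\nabla\check f}\big)+1-|\nabla y|^2+O(w^2)
=-|\nabla\check f-\nabla y|^2+O(w^2).
\]
Therefore $\check Z=O(e^{-3u/2})$.

\textbf{A nonnegative supersolution cannot decay this fast.} Return to the original coordinates. Let $\omega=(e^{5(u-L)/4}-1)_+$, cut off between $u=L'$ and $u=L'+1$. Since $(5/4)^2-5/4>1/4$, for large $L$ we have
\[
\partial_t\omega+\Delta\omega-R\omega\ge\tfrac14e^{5(u-L)/4}\qquad\text{on }\{L<u<L'\}.
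\]
The corner at $u=L$ adds a nonnegative measure. As $Z\ge0$ and $\Box Z\ge0$,
\[
\frac d{dt}\int Z\omega\ge\frac14\int_{\{L<u<L'\}}Z-Ce^{5L'/4}\int_{\{L'<u<L'+1\}}Z .
\]
The integral on the left is bounded in time. Averaging gives
\[
\int_{\{L<u<L'\}}\check Z\le C(L')^{n/2}e^{5L'/4}e^{-3L'/2}.
\]
Letting $L'\to\infty$ shows that $\check Z=0$ on $\{u>L\}$.

\textbf{Translating in time.} For each $k$ there is now a time $\tau_k\ge0$ such that the integral of $Z$ over $\{L<u<L+k,\ |t-\tau_k|\le k\}$ is at most $1/k$. Choose $j(k)$ very large compared with $k$ and $\tau_k$. Translate $g_{j(k)}$ and $f_{j(k)}$ in time by $\tau_k$, and compose the identifications with the corresponding soliton diffeomorphism.

This replaces $t_j$ by $t_j+\lambda_j^2\tau_k$. If $j(k)$ grows fast enough, the new time is less than $2t_j$, and \eqref{blowup} still holds. The estimates proved so far persist, since their constants do not depend on time. Any new limit has $Z=0$ on $\{u>L\}$.
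\end{proof}

We assume from now on that this translation has been made.

\begin{lemma}\label{negligible}
Let $E=\min(1,|\Delta f_j-A|)$. For every $\tau$ we have $\int_{t-\tau}^t\int E\,d\nu_{x,t;s}\,ds=o(1)$.
\end{lemma}

\begin{proof}
Fix a point $(z,t_0)$ of the limit with $u>L$, where $t_0$ is as large as we like. By Lemma \ref{average} and \eqref{boxZ},
\[
o(1)=Z(z,t_0)=\int Z\,d\nu_{z,t_0;s}+2\int_s^{t_0}\!\!\int|\Rc-\nabla^2f_j|^2\,d\nu_{z,t_0;s'}\,ds' .
\]
The negative part of $Z$ contributes $o(1)$, by Lemma \ref{potential} and \eqref{tight}. So both $\int|Z|\,d\nu_{z,t_0;s}$ and the double integral tend to zero. Since $A-\Delta f_j=Z-\tr(\Rc-\nabla^2f_j)$, Lemma \ref{harnack} applies to $E$.
\end{proof}

\subsection{A Lower Bound for the Potential}

\begin{theorem}\label{lower}
We have $f_j\ge-o(1)$.
\end{theorem}

\begin{proof}
Write $f=f_j$, and let $\Psi=\Upsilon(A)-f$, with $\Upsilon$ as in \eqref{upsilon}. Since $\Upsilon\ge0$, it is enough to prove $\Psi\le o(1)$.

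In the limit, $A=R_B+O(w)$ for large $u$. Since $A$ is a nonnegative supersolution, \eqref{half} gives $A\ge c(L)$ on $\{\hu\le L\}$. So $\Psi$ is bounded on each cap, uniformly in time. For large $u$, the limit of $\Psi$ is $O(u^2w)$ by \eqref{upsilon}.

Let $\Psi^*$ be the supremum, over bounded sequences of points, of the upper limit of $\Psi$ along the sequence. It is finite. Suppose that $\Psi^*>0$. Fix $L$ so that the limit of $\Psi$ is less than $\Psi^*/4$ on $\{u\ge L-1\}$. Constants may now depend on $L$.

\textbf{The evolution of $\Psi$ on $\{\hu\le L\}$.} Let $\kappa_1$ and $\kappa_2$ be the Ricci eigenvalues of the Bryant soliton at a point where $R_B=A$. Define
\[
P=\kappa_2\,g+\frac{\kappa_1-\kappa_2}{1-A}\,df\otimes df .
\]
Its coefficients are bounded. It satisfies $\tr P=A$, $P(\nabla f)=\kappa_1\nabla f$, and $|P|^2=\kappa_1^2+n\kappa_2^2$. Differentiating $\Psi$ gives
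\[
\nabla^2f(\nabla f)=-\tfrac12\nabla A=\kappa_1(\nabla f+\nabla\Psi).
\]
Consequently
\[
|\nabla^2f|^2\ge|P|^2+2\ip{\nabla^2f-P}{P}
=|P|^2+2\kappa_2(\Delta f-A)+2\kappa_1\frac{\kappa_1-\kappa_2}{1-A}\ip{\nabla\Psi}{\nabla f}.
\]
Where $E=1$ we use $|\nabla^2f|^2\ge0$ instead. In both cases $|\nabla^2f|^2\ge|P|^2-CE-C|\nabla\Psi|$. Next, \eqref{boxZ} gives
\[
\Box\Psi=1-\kappa_1^{-1}|\nabla^2f|^2-4\kappa_1^2\Upsilon''(A)|\nabla f+\nabla\Psi|^2 .
\]
On the Bryant flow $\Psi=0$, so the same formula shows that $1-\kappa_1^{-1}|P|^2-4\kappa_1^2\Upsilon''(A)(1-A)=0$ for every $A\in(0,1]$. Subtracting,
\begin{equation}\label{boxPsi}
\Box\Psi\le C_1\big(|\nabla\Psi|+|\nabla\Psi|^2+E\big).
\end{equation}

\textbf{A strong maximum principle.} Let $\delta=\min(\Psi^*/2,1/(4C_1))$ and $0<\epsilon<\delta$. Define
\[
\xi=\min(\Psi^*+2\epsilon-\Psi,\ \delta)
\]
on $\{\hu\le L\}$. It equals $\delta$ near the boundary, and we extend it by $\delta$ to $M_j$. On any bounded time interval, $\xi\ge\epsilon$ for large $j$. Where $\xi<\delta$, \eqref{boxPsi} gives
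\[
\Box\sqrt\xi\ge\frac1{2\sqrt\xi}\Big(\frac{|\nabla\xi|^2}{4\xi}-C_1|\nabla\xi|-C_1E\Big)\ge-C_1^2\sqrt\xi-\frac{C_1E}{\sqrt\epsilon}.
\]
Since $\xi$ is a minimum, the resulting inequality holds on all of $M_j$ in the sense of distributions. Take $\tau$ from \eqref{half}. By \eqref{duhamel} and Lemma \ref{negligible}, at points with $\hu\le L$,
\[
\sqrt{\xi(x,t)}\ge e^{-C_1^2\tau}\int\sqrt\xi\,d\nu_{x,t;t-\tau}-o(1)\ge\tfrac12e^{-C_1^2\tau}\sqrt\delta-o(1).
\]
By the definition of $\Psi^*$, there is a bounded sequence of such points with $\xi\le3\epsilon$ for infinitely many $j$. For small $\epsilon$ this is a contradiction.
\end{proof}

\subsection{A Map to the Bryant Soliton}

\begin{theorem}\label{map}
There are harmonic map heat flows $F_j:(M_j,g_j(t))\to(\real^N,g_B(t))$, defined on time intervals which exhaust $(-\infty,0]$, such that $H$ is uniformly bounded and, for every $\tau$,
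\[
\int_{t-\tau}^t\int|H|\,d\nu_{x,t;s}\,ds=o(1)\qquad\text{for }t\le0 .
\]
\end{theorem}

\begin{proof}
Fix a small $\epsilon>0$, then a large $T'$, and let $j$ be large. Functions on the target are composed with $F$ without further mention. Put $\phi=R_B+\phi_4$. By Lemma \ref{brysuper},
\[
R_B\le\phi\le CR_B,\qquad |\nabla^2\phi|\le CR_B^2,\qquad \Box\phi\ge2\Lambda\phi+cR_B^3 .
\]

\textbf{The initial map.} Use geodesic polar coordinates $(d,\theta)$ for $g_B(-T')$. Choose a smooth function $\sigma(d)$ such that $0\le\sigma\le d$, $|\sigma'|\le1+\epsilon^2/d$, and
\[
\sigma=0\ \text{ for }d\le d_0\text{ and for }d\ge3L_j,\qquad \sigma=d\ \text{ for }d_1\le d\le L_j .
\]
This is possible because $1/d$ is not integrable at infinity. Here $d_0$ is large, and $d_0$ and $d_1$ depend only on $\epsilon$. At time $-T'$ define $F(d,\theta)=(\sigma(d),\theta)$, and send the rest of $M_j$ to $o$. Then $|H_+|\le C\epsilon^2/d+Ce^{-3u/4}$ where $F$ is not constant, while $R_B\circ F\ge c/d$. So initially
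\begin{equation}\label{Hplus}
|H_+|<\epsilon\phi .
\end{equation}

\textbf{The bound \eqref{Hplus} is preserved.} Consider a first point of equality. Extend $H_+/|H_+|$ from that point by parallel transport, and pair it with $H$. This gives a smooth function touching $|H_+|$ from below, so we may compute with \eqref{boxH}. Let $H_i$ be the eigenvalues of $H$, and let $K_{ik}\ge cR_B^2$ be the sectional curvatures of the target in an eigenbasis. Then
\[
\Box|H_+|\le2\sum_{i\ne k}\frac{(H_i)_+}{|H_+|}(1+H_i)K_{ik}H_k\le2(1+|H_+|)\Lambda|H_+|-cR_B^2|H_-| .
\]
Using \eqref{chain} and $|H_+|=\epsilon\phi\le C\epsilon R_B$, we get
\[
\Box(\epsilon\phi-|H_+|)\ge(c\epsilon-C\epsilon^2)R_B^3+(c-C\epsilon)R_B^2|H_-|>0,
\]
which is impossible. So the flow exists up to $t=0$ and satisfies \eqref{Hplus}.

\textbf{A preimage of the tip.} Consider the fixed sphere $\Sigma=\{d=d_2\}$ in $M_j$, with $d_2$ much larger than $d_1+T'$ but independent of $j$. Near $\Sigma$ the domain has bounded geometry during $[-T',0]$, and $F$ starts as the identity. So $|\partial_tF|\le C$ on $\Sigma$, and $F(\Sigma,t)$ never meets $o$. Hence $F(\Sigma,0)$ winds once around $o$. As $\Sigma$ bounds a compact cap, degree modulo two gives a point $x_j$ in that cap with $F(x_j,0)=o$.

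\textbf{Comparing the potentials.} Let
\[
G=(u+\sqrt\epsilon R_B)\circ F-f_j .
\]
On the target, $cR_B^2\le\Rc\le R_B$, $|\Rc|^2\ge R_B^2/N$, and $|\nabla^2R_B|\le CR_B^2$. By \eqref{soliton}, \eqref{chain}, and \eqref{Hplus}, for small $\epsilon$,
\[
\Box G=-\ip{\Rc}{H}+2\sqrt\epsilon|\Rc|^2-\sqrt\epsilon\ip{\nabla^2R_B}{H}\ge cR_B^2|H_-| .
\]

At time $-T'$, Lemma \ref{potential} gives $G\ge-C_\epsilon w-o(1)$, with $C_\epsilon$ independent of $T'$. Everywhere $G\ge-|f_j|$, and $f_j$ has bounded mean and variance under $\nu_{x_j,0;-T'}$. So \eqref{tight} and Lemma \ref{exit} give
\[
\int G\,d\nu_{x_j,0;-T'}\ge-C_\epsilon e^{-cT'}-o(1)\ge-\epsilon,
\]
if $T'$ was chosen large enough. Now \eqref{duhamel} and Theorem \ref{lower} yield
\begin{equation}\label{key}
0\le c\int_{-T'}^0\int R_B^2|H_-|\,d\nu_{x_j,0;s}\,ds\le\sqrt\epsilon+\epsilon-f_j(x_j,0)\le3\sqrt\epsilon .
\end{equation}
In particular $f_j(x_j,0)\le1$. So $\hu(x_j,0)\le C$, with $C$ independent of $\epsilon$ and $T'$.

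\textbf{Conclusion.} Let $\epsilon\to0$ and $T'\to\infty$ slowly with $j$. Then $H_+\to0$ uniformly, and $(x_j,0)$ is a bounded sequence. Since $\Box(u\circ F)$ is bounded, $\int u\circ F\,d\nu_{x_j,0;s}\le C|s|$. So on bounded time intervals $R_B\circ F$ is bounded below outside a set of small measure, and \eqref{key} gives $\int_{-\tau}^0\int|H|\,d\nu_{x_j,0;s}\,ds\to0$ for every $\tau$. Lemma \ref{harnack} finishes the proof.
\end{proof}

We can now bound the curvature in the inner region.

\begin{lemma}\label{regular}
On bounded sets with $t\le0$, the curvature of $g_j$ is uniformly bounded, and $H\to0$ uniformly with all derivatives.
\end{lemma}

\begin{proof}
Let $(x,t)$ lie in such a set, and let $0<\tau<1$. Let $\Xi_1,\dots,\Xi_N$ be normal coordinates for $g_B(t)$ at $F_j(x,t)$, cut off at a fixed radius. Put $z_i=\Xi_i\circ F_j$. By \eqref{chain}, $|\Box z_i|\le C$.

Let $y_i$ solve the heat equation with $y_i=z_i$ at time $t-\tau$. Then $|y_i-z_i|\le C\tau$. Applying \eqref{duhamel} to $(y_i-z_i)^2$ gives
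\[
\int_{t-\tau}^t\int|\nabla(y_i-z_i)|^2\,d\nu_{x,t;s}\,ds\le C\tau^2 .
\]
The function $(\ip{d\Xi_i}{d\Xi_k}_{g_B}-\delta_{ik})^2\circ F_j$ vanishes at $(x,t)$, and $\Box$ of it is bounded. So its mean is at most $C\tau$ at these times. Since $\ip{\nabla z_i}{\nabla z_k}=(I+H)(d\Xi_i,d\Xi_k)$, Theorem \ref{map} gives
\[
\int_{t-\tau}^t\int|\ip{\nabla y_i}{\nabla y_k}-\delta_{ik}|\,d\nu_{x,t;s}\,ds\le C\tau^{3/2}+o(1).
\]
Subtract constants so that $y_i(x,t)=0$. By Lemma \ref{volume}, (C3) applies with $\tau=r^2/\epsilon$ and a small fixed $r$. This bounds the curvature.

Shi's estimates and local estimates for $F_j$ now bound all derivatives of $H$ on bounded sets. Let $\chi$ be a cutoff function of $\hu$, equal to $1$ on the given set. Then $\Box(\chi|H|^2)$ is bounded, and \eqref{duhamel} gives
\[
|H|^2(x,t)\le\frac1\tau\int_{t-\tau}^t\int|H|^2\,d\nu_{x,t;s}\,ds+C\tau=o(1)+C\tau .
\]
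So $H\to0$ uniformly. Its derivatives tend to zero by interpolation.
\end{proof}

\subsection{Gluing the Inner and Outer Maps}

\begin{theorem}\label{glue}
After enlarging $D$ and passing to a subsequence, there are diffeomorphisms $F_j^0:M_j\to S^{n+1}$ with the following properties at the unrescaled time $t_j$. They are the identity on $\{\rho\ge D\lambda\}$, and their distortion $H$ with respect to $g_j$ and $\bar g$ tends to zero uniformly on $M_j$.
\end{theorem}

\begin{proof}
Fix a large $L$. On compact subsets of $\{u>L,\ t\le0\}$, Lemma \ref{regular} gives $R_B\circ F_j=R_{g_j}+o(1)\ge c$, so the images stay bounded. A subsequence converges smoothly to a map $F_\infty$ with $F_\infty^*g_B=g_\infty$. Local isometries are harmonic, so $F_\infty$ does not depend on time. At each $x\ne o$, the value $u(x,t)$ increases at an asymptotically linear rate as $t\to-\infty$. Thus $F_\infty$ is defined on all of $\real^N\setminus\{o\}$.

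We claim that $F_\infty\in O(N)$. By Lemma \ref{exp} and \eqref{upsilon},
\[
u(F_\infty(x),t)-u(x,t)=\Upsilon(R_{g_\infty}(x,t))-\Upsilon(R_B(x,t))\to0\qquad\text{as }t\to-\infty .
\]
The absolute value of this difference is nonincreasing in $t$, because $\partial_tu=R_B-1$ is a decreasing function of $u$. So the difference vanishes, and $F_\infty$ preserves each sphere about $o$. Letting $t\to-\infty$ in Lemma \ref{exp} shows that it acts isometrically on each sphere.

In a fixed radial coordinate $\varsigma$ we therefore have $F_\infty(\varsigma,\theta)=(\varsigma,Q(\varsigma)\theta)$ with $Q(\varsigma)\in O(N)$. The mixed components of $g_\infty-g_B$ give $\psi_B|Q'|\le Ce^{-3u/4}|\partial_\varsigma|_{g_B(t)}$. As $t\to-\infty$ the length $|\partial_\varsigma|$ grows at most polynomially, since $|\Rc|\le C/u$. So $Q'=0$, which proves the claim.

It follows that $g_\infty=g_B$ on $\{u>L,\ t\le0\}$. After composing with $Q^{-1}$, the maps $F_j(\cdot,0)$ converge smoothly to the identity there. Interpolate between $F_j(\cdot,0)$ and the identity on $\{L+1\le u\le L+2\}$.

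On the cap, $F_j$ is a local diffeomorphism, so $u\circ F_j$ attains its maximum on the boundary. The image of the cap is therefore bounded, and by \eqref{blowup} we may regard it as part of the model. Extending by the identity defines $F_j^0$. Its distortion tends to zero on every cap. By \eqref{poly} it is uniformly small where $\rho/\lambda$ is large. Finally, a local diffeomorphism from a closed connected manifold to $S^{n+1}$ is a diffeomorphism.
\end{proof}

\section{Bounds Yielding Convergence and Uniqueness}\label{sec:conv}

We return to the unrescaled flows, and set $\varrho=\rho+\lambda$. By \eqref{modelbds} and (A3), $|\overline{\Rm}|\le C\varrho^{-2}$.

\subsection{A Barrier on the Model Flow}

\begin{lemma}\label{barrier}
After decreasing $t_1$, there are $p>2$ and a smooth function $\Phi$ on $S^{n+1}\times(0,t_1]$ such that, with respect to $\bar g$,
\[
c\varrho^{-p}\le\Phi\le C\varrho^{-p},\qquad \varrho|\nabla\Phi|+\varrho^2|\nabla^2\Phi|\le C\Phi,\qquad \Box\Phi\ge(2\Lambda+c\varrho^{-2})\Phi .
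\]
\end{lemma}

\begin{proof}
Choose $p>2$ with $\frac12pa\ge2\sup\rho^2\Lambda+2$. With $\phi_p$ from Lemma \ref{brysuper}, let
\[
\Phi=e^{C_0t}\lambda^{-p}\phi_p(\rho/\lambda).
\]
By (A2) there are $D_1$ and $r_1<r_0/2$ such that $v\le p^{-2}$ on $\{D_1\lambda\le\rho\le r_1\}$ for small $t$. We take $D_1$ so large that $\Phi=e^{C_0t}\rho^{-p}$ for $\rho\ge D_1\lambda$.

On $\{D_1\lambda\le\rho\le r_1\}$, the last inequality follows from \eqref{psi}. On $\{\rho\ge r_1\}$ it holds if $C_0$ is large. On $\{\rho\le D_1\lambda\}$ it follows for small $t$ from Lemma \ref{brysuper}, \eqref{blowup}, and $\lambda\lambda'\to0$. The other bounds follow from \eqref{modelbds} and \eqref{blowup}.
\end{proof}

\begin{lemma}\label{stability}
There is $\epsilon_0>0$ with the following property. Let $F$ be a harmonic map heat flow from a closed Ricci flow on $[t',t_1]$ to the model. If $\epsilon\le\epsilon_0$ and
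\[
|H|<\epsilon\lambda(t')^p\,\Phi\circ F
\]
at time $t'$, then $F$ exists and satisfies this bound on all of $[t',t_1]$.
\end{lemma}

\begin{proof}
Since $\lambda$ is nondecreasing, the bound implies $|H|\le C\epsilon$. So $F$ exists as long as the bound holds. When $H$ is small, $|\nabla dF|\le C|\nabla H|$, because the symmetric tensor $\nabla dF$ is recovered from $\nabla H$ by the Christoffel formula. By \eqref{boxH} and Kato's inequality, where $H\ne0$,
\[
\Box|H|\le(2\Lambda+C\varrho^{-2}|H|)|H|+C\big|\nabla|H|\big|^2 .
\]
At a first point of equality, $|\nabla|H||\le C|H|/\varrho$. There \eqref{chain} and Lemma \ref{barrier} give
\[
\Box\big(\epsilon\lambda(t')^p\,\Phi\circ F-|H|\big)\ge(c-C\epsilon)\varrho^{-2}|H|>0,
\]
which is impossible.
\end{proof}

\subsection{Convergence to the Model Flow}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the second part. The diffeomorphism $F_j^0$ of Theorem \ref{glue} is the identity on $\{\rho\ge D\lambda\}$, so it sends the rest of $M_j$ into $\{\rho<D\lambda\}$. Use the uniform convergence $H\to0$ where $\rho/\lambda$ is bounded, and \eqref{poly} with $q>p$ where it is large. This gives
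\[
|H|<\epsilon_j\lambda(t_j)^p\,\Phi\circ F_j^0,\qquad\epsilon_j\to0 .
\]
Let $F_j$ now denote the harmonic map heat flow into the model which starts from $F_j^0$ at time $t_j$. By Lemma \ref{stability}, it exists on $[t_j,t_1]$ with $|H|\le C\epsilon_j$. In particular it consists of diffeomorphisms.

The metrics $(F_j)_*g_j$ solve Ricci--DeTurck flow with background $\bar g$, and converge uniformly to $\bar g$. By interior estimates \cite[Appendix~A]{BK}, they converge smoothly on $[t',t_1]$ for each $t'>0$. Hence the DeTurck vector fields, which generate the motion of $F_j$, tend to zero smoothly there. Set $\Theta_j=F_j(\cdot,t_1)^{-1}$. Then
\[
F_j(\cdot,t)\circ\Theta_j\to\mathrm{id},\qquad \Theta_j^*g_j(t)\to\bar g(t)
\]
locally smoothly for $t\in(0,t_1]$. Continuous dependence on initial data extends the second limit to $(0,T]$.

Let $x$ lie in a compact subset of $U$. Near $x$, both $g_j$ and $\bar g$ are smoothly bounded for a short time independent of $j$, by Theorem \ref{outer}. There $F_j$ starts as the identity and is uniformly Lipschitz. Local estimates give $|\partial_tF_j(x,t)|\le C$ for as long as $F_j(x,t)$ stays near $x$. So $F_j(x,t)$ is within $Ct$ of $x$ for small $t$. For each fixed $t>0$, the distance from $F_j(x,t)$ to $\Theta_j^{-1}(x)$ tends to zero. Hence $\Theta_j^{-1}\to\mathrm{id}$ locally uniformly on $U$. This proves the second part.

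For the first part, apply the second to the constant sequence $(M_i,g_i)=(M,g)$, with $U_i=U$. Since $\Theta_i^*g(T)\to\bar g(T)$ smoothly, a subsequence of the $\Theta_i$ converges smoothly to a diffeomorphism $\Theta$. It satisfies $\Theta^*g(t)=\bar g(t)$ for all $t$, and its restriction to $U$ is the inclusion.
\end{proof}

\appendix
\section{Notation}

\begin{tabular}{l l l}
Symbol & Meaning & Introduced in\\[2pt]
$N$, $a$ & $n+1$ and $2(n-1)$ & Section \ref{sec:setup}\\
$\bar g$, $\lambda$ & The model flow and the size of its tip & Definition \ref{def:model}\\
$\rho$, $\ell$ & Truncated radius of the model, and $\min(\rho,\sqrt t)$ & Section \ref{sec:setup}\\
$g_B$, $u$, $\Upsilon$ & The Bryant flow and its potential $u=\Upsilon(R_B)$ & Section \ref{sec:setup}\\
$\Lambda$ & Largest eigenvalue of curvature on symmetric tensors & Section \ref{sec:setup}\\
$H$ & Distortion $dF\circ dF^*-I$ of a map & Section \ref{sec:setup}\\
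$\mathsf e$, $m$ & Energy density and its local average & Section \ref{sec:outer}\\
$\hu$, $w$ & Truncation of $u$ on $M_j$, and $e^{-3\hu/4}$ & Section \ref{sec:heat}\\
$A$, $Z$ & $1-|\nabla f|^2$ and $A-2\Delta f+R$ & Section \ref{sec:rigid}
\end{tabular}

\end{document}
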